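\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}
\title{Quasi-isometries, Nilpotent Groups and Pansu's Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F65, 20F18, 22E25, 53C17}
\keywords{Pansu's theorem, Carnot group, nilpotent Lie group, quasi-isometry}

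\begin{abstract}
By Pansu's theorem, quasi-isometric simply connected nilpotent Lie groups have isomorphic asymptotic cones. It is conjectured that the groups themselves are isomorphic. We prove this when the cone has only affine bi-Lipschitz maps and satisfies a rank condition on its first layers. The result covers the unitriangular groups, generic groups in families of every step at least three, and all other groups with the same cones as these.
\end{abstract}

\maketitle

\section{Introduction}

Seen from far away, a simply connected nilpotent Lie group $G$ looks like a Carnot group (Definition \ref{carnot}). This group $G_\infty$, the asymptotic cone of $G$, retains only the leading part of the Lie bracket. From step three onwards, continuous families of non-isomorphic groups can share one cone.

Pansu's theorem (Theorem \ref{pansu}) says that Lipschitz maps between Carnot groups are differentiable almost everywhere. One of its original applications was to show that quasi-isometric nilpotent Lie groups have isomorphic cones \cite{Pan89}. It left open a central question about the geometry of these groups \cite{FM,Cor}: \emph{are quasi-isometric simply connected nilpotent Lie groups isomorphic?} The answer is conjectured to be yes. Pansu's result gives this when both groups are Carnot, in particular in step two.

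Later progress has come from invariants. Shalom \cite{Sha} proved that Betti numbers are quasi-isometry invariants. Sauer \cite{Sau} obtained the real cohomology algebra, and Gotfredsen and Kyed \cite{GK} extended this to groups without lattices. Llosa Isenrich, Pallier and Tessera \cite{LPT} separated some groups from their cones by Dehn functions. See \cite{MST} for recent work on cohomology and blow-downs of quasi-isometries. These invariants distinguish many particular groups, but they are not known to determine the Lie algebra.

In this paper we construct the isomorphism directly from the quasi-isometry. The starting point is the proof of Pansu's theorem by Pinamonti and Speight \cite{PS}, which uses only horizontal derivatives and compares them at nearby points. We use these two principles at large scales, where the lower order terms of the bracket have to be recovered as well.

The main result is Theorem \ref{main}. Let $W_1,\ldots,W_s$ be the layers of the cone $G_\infty$, and choose $k\geq1$ so that the $(k+1)$st term of the lower central series of $G$ is abelian. One can always take $k=\lfloor s/2\rfloor$, and $k=1$ works for metabelian groups. We make two assumptions on the cone (Definition \ref{hyp}):
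\begin{itemize}
\item every bi-Lipschitz homeomorphism of $G_\infty$ is affine;
\item for $j\leq k$, no non-zero $a\in W_j\otimes\C$ has $\ad_a$ of rank at most one.
\end{itemize}
\emph{Then every simply connected nilpotent Lie group quasi-isometric to $G$ is isomorphic to $G$.} Moreover, on the abelianization every quasi-isometry agrees with an isomorphism up to an error smaller than any power of the distance. It follows that a finitely generated group quasi-isometric to $G$ is virtually a lattice in $G$ (Corollary \ref{discrete}).

The hypotheses hold for the unitriangular $n\times n$ matrices with $n\geq4$, and so for all groups with that cone (Corollary \ref{unitri}). They hold for every non-abelian metabelian group, for instance every group of step three, whose cone has only scalar graded derivations (Corollary \ref{scalar}). They also hold for generic relators in natural families of every step $s\geq3$ (Corollary \ref{generic}). In all these cases the conjecture is settled for the whole class of groups with the given cone, and this class can have continuous moduli (Example \ref{moduli}).

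We now describe the proof. The derivative of a quasi-isometry satisfies the Maurer--Cartan equation. If we could average this equation, we would obtain a homomorphism, but the equation is quadratic. We therefore make the derivative almost constant, one layer at a time, by multiplying the map by small correcting factors. Once the remaining layers commute, the equation is linear in them and can be averaged.

Two observations make this work. First, the corrections need not be bounded. It is enough that they have size $R^{o(1)}$ on a ball of radius $R$, because a polynomial without zeros cannot decay faster than a power. Second, a bound of this strength follows from a blow-up argument. If it failed, comparing the map with its own translates would give a non-polynomial solution of a linear system on the cone, and the rank condition excludes this (Lemmas \ref{finite} and \ref{liouville}). This is carried out in Proposition \ref{first} for the first layer and in Proposition \ref{next} for the others.

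Several ingredients come from elsewhere. The blow-up follows the scaling method of Simon \cite{Sim}, in the spirit of the large scale regularity of Avellaneda and Lin \cite{AL}. Lemma \ref{finite} is a version of the finiteness criterion of Tanaka \cite{Tan} and Ottazzi--Warhurst \cite{OW}. The treatment of the quadratic term in Proposition \ref{first} is modelled on Young integration. To check the first hypothesis in examples we use theorems of Capogna--Cowling \cite{CC}, Cowling--Ottazzi \cite{CO} and Kleiner--M\"uller--Xie \cite{KMX}.

We do not prove the conjecture in general. The method does not cover cones with non-affine bi-Lipschitz maps, such as the model filiform groups or products with a Euclidean or Heisenberg factor.

\section{Preliminaries}

All nilpotent Lie groups are connected and simply connected. We identify such a group with its Lie algebra by the exponential map. Thus the identity is $0$, and Lebesgue measure is a bi-invariant Haar measure.

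\subsection{Nilpotent groups and Carnot groups}

\begin{definition}\label{carnot}
A \emph{Carnot group} is a nilpotent Lie group whose Lie algebra has a decomposition $V_1\oplus\cdots\oplus V_s$ with $[V_1,V_i]=V_{i+1}$, where $V_{s+1}=0$. A homomorphism or derivation is \emph{graded} if it preserves the layers. A map is \emph{affine} if it is a graded isomorphism followed by a left translation.
\end{definition}

Let $H$ be a nilpotent Lie group of step $s$, with Lie algebra $\fh$ and lower central series $\fh^1=\fh$, $\fh^{j+1}=[\fh,\fh^j]$. Choose subspaces with $\fh^j=V_j\oplus\fh^{j+1}$, let $\pi_j$ be the projection onto $V_j$, and fix a Euclidean norm on $\fh$. For $t\geq1$ put
\[
\delta_t=\sum_j t^j\pi_j,\qquad [a,b]_t=\delta_t^{-1}[\delta_ta,\delta_tb].
\]
As $t\to\infty$ these brackets converge to the bracket given by $[a,b]_\infty=\pi_{i+j}[a,b]$ for $a\in V_i$ and $b\in V_j$. Let $H_t$ be the group with bracket $[\cdot,\cdot]_t$. Then $H_1=H$, the map $\delta_t\colon H_t\to H$ is an isomorphism, and $H_\infty$ is a Carnot group. The map $p=\pi_1\colon H_t\to V_1$ is a homomorphism for every $t$.

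We regard vectors as left invariant vector fields. Those in $V_1$ are \emph{horizontal}, and $\nabla$ denotes the horizontal gradient. The vector fields of $H_t$ converge smoothly to those of $H_\infty$.

A vector valued function is called \emph{affine} if it has the form $c+\Lambda\circ p$ with $\Lambda$ linear, and $\Lambda$ is its \emph{slope}. A distribution on $H_\infty$ which is annihilated by all products of $m$ horizontal vector fields, for some $m$, is a polynomial \cite[Chapter 1]{FS}.

For a second group $G$ we use the same notation, with layers $W_j$ in place of $V_j$.

\subsection{Distances and quasi-isometries}

Let $d_t$ be the Carnot--Carath\'eodory distance on $H_t$ determined by $V_1$. Write $d=d_1$, let $B(x,r)$ be the open ball for $d$, and put $B(r)=B(0,r)$. We use the following standard facts \cite{Pan83,Bre}.
\begin{itemize}
\item $d(\delta_tx,\delta_ty)=t\,d_t(x,y)$, and $d_t\to d_\infty$ locally uniformly. The $d_t$-balls about $0$ of a given radius lie in a fixed compact set.
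\item $p$ maps $B(x,r)$ onto the Euclidean ball of radius $r$ about $p(x)$.
\item For large $R$ we have $\{|y|<R^{1/2}\}\subset B(R)\subset\{|y|<R^{s+1}\}$.
\end{itemize}
A polynomial on $H_\infty$ which is $O(r^{3/2})$ on the ball of radius $r\geq1$ has homogeneous degree at most one, so it is an affine function.

A map $F\colon H\to G$ is a \emph{quasi-isometry} if for some $L$ and $C$ its image is $C$-dense and
\[
L^{-1}d(x,y)-C\leq d(F(x),F(y))\leq Ld(x,y)+C .
\]
Left invariant Riemannian distances give the same notion, as do word metrics on lattices.

\subsection{Pansu's theorem and rigidity of the cone}

\begin{theorem}[Pansu \cite{Pan89}]\label{pansu}
A Lipschitz map between Carnot groups is differentiable almost everywhere, and its differential is a graded homomorphism. For a bi-Lipschitz homeomorphism the differential is almost everywhere a graded isomorphism.
\end{theorem}

\begin{definition}\label{hyp}
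The group $G$ satisfies $(\mathrm R)$ if every bi-Lipschitz homeomorphism of $G_\infty$ is affine. It satisfies $(\mathrm A_j)$ if, for every non-zero $a\in W_j\otimes\C$, the map $[a,\cdot\,]_\infty$ has rank at least two on $\fg\otimes\C$.
\end{definition}

Both conditions depend only on $G_\infty$.

\subsection{Logarithmic derivatives and averages}

For a smooth map $F$ from an open subset of $H$ to $G$, let $\omega_F=F^{-1}dF$. We view this $1$-form as a function with values in $\Hom(\fh,\fg)$. It satisfies the Maurer--Cartan equation
\begin{equation}\label{MC}
d\omega_F(X,Y)=X\omega_F(Y)-Y\omega_F(X)-\omega_F([X,Y])=-[\omega_F(X),\omega_F(Y)].
\end{equation}
If $v$ is a smooth $\fg$-valued function and $F'=F\exp(-v)$, then
\begin{equation}\label{gauge}
\omega_{F'}=\sum_{m\geq0}\frac{1}{m!}\ad_v^m\omega_F-\sum_{m\geq0}\frac1{(m+1)!}\ad_v^m\,dv .
\end{equation}
The \emph{rescaling of $F$ at $(x,r)$} is the map $\widetilde F(y)=\delta_r^{-1}F(x\delta_ry)$ from $H_r$ to $G_r$. At corresponding points,
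\begin{equation}\label{scale}
\pi_i\,\omega_{\widetilde F}(X)=r^{1-i}\,\pi_i\,\omega_F(X)\qquad\text{for }X\in V_1 .
\end{equation}

Every quasi-isometry $F$ lies at bounded distance from a smooth map with bounded logarithmic derivative. To see this, take a uniform smooth partition of unity $\psi_i$ associated with a net $x_i$ in $H$. Send $x$ to the point $z$ with $\sum_i\psi_i(x)\log(z^{-1}F(x_i))=0$. This equation is solved uniquely, layer by layer, by a polynomial in the data. The solution is equivariant under left translations, which gives the uniform bounds.

Fix a smooth even function $\chi\geq0$ on $\fh$ with integral one and small support. For $r\geq1$ let $\chi_r$ be the multiple of $\chi\circ\delta_r^{-1}$ with integral one. It is supported in $B(r)$, and $\int|Y\chi_r|\leq C|Y|/r$ for all $Y\in\fh$. The operator $S_ru(x)=\int u(z)\chi_r(z^{-1}x)\,dz$ fixes affine functions. Hence, for every affine function $a$,
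\begin{equation}\label{smooth}
|S_ru-a|(x)+r|\nabla(S_ru-a)|(x)\leq C\sup_{B(x,r)}|u-a| .
\end{equation}
If $\omega=\omega_F$ is defined on $B(R)$ and $\overline\omega=\int\chi_R\,\omega$, then integrating \eqref{MC} by parts gives
\begin{equation}\label{average}
\Big|\overline\omega([X,Y])-\int\chi_R\,[\omega(X),\omega(Y)]\Big|\leq\frac{C}{R}|X||Y|\sup|\omega| .
\end{equation}

\section{Affine approximation at large scales}

Not every component of a quasi-isometry can be approximated by affine functions.

\begin{example}
Let $G$ be non-abelian, let $Z\in W_s$, and let $\varphi$ be any smooth Lipschitz function on $W_1$. Then $F(x)=x\exp(\varphi(p(x))Z)$ is a quasi-isometry of $G$, and $\omega_F=\mathrm{Id}+d(\varphi\circ p)\,Z$. So the last component of $\omega_F$ may oscillate on all scales.
\end{example}

In this section we develop the tools which exclude such behaviour in a layer satisfying $(\mathrm A_j)$, and apply them to the first layer. For a function $u$ we write
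\[
b_u(x,r)=\inf_{a\text{ affine}}\ \sup_{B(x,r)}|u-a| .
\]

\subsection{Algebraic and compactness lemmas}

\begin{lemma}\label{finite}
Suppose $G$ satisfies $(\mathrm A_j)$. There is an integer $m$ with the following property. Let $Y_i$, for $j\leq i\leq s$, be $W_i$-valued distributions on an open subset of $G_\infty$ such that
\[
XY_{i+1}=[Y_i,X]_\infty\qquad\text{for all }X\in W_1\text{ and }j\leq i<s .
\]
Then every product of $m$ horizontal vector fields annihilates $Y_j$.
\end{lemma}

\begin{proof}
Let $\fn$ be the complexified Lie algebra of $G_\infty$ and $U$ its graded enveloping algebra. Let $M$ be the left $U$-module generated by the spaces $W_i^*$, for $j\leq i\leq s$, placed in degree $-i$, with the relations
\[
X\cdot\phi=\phi([\,\cdot\,,X]_\infty)\qquad\text{for }X\in W_1,\ \phi\in W_{i+1}^*,\ j\leq i<s .
\]
It is graded and finitely generated. A solution of the system defines a homomorphism from $M$ to the distributions, by $\phi\mapsto\phi\circ Y_i$. So it suffices to show that $M$ is finite dimensional.

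First consider $M/[\fn,\fn]M$, a finitely generated module over the polynomial ring on $W_1\otimes\C$. Its fibre at a complex covector $\xi\neq0$ is dual to the space of tuples $c_i\in W_i\otimes\C$ with
\[
\xi(X)c_{i+1}=[c_i,X]_\infty\qquad\text{for all }X\in W_1\otimes\C .
\]
The span of such a tuple is an ideal, on which $W_1$ acts by multiples of a single operator. Therefore $[\fn,\fn]$ acts trivially on it. So $[c_j,\cdot\,]_\infty$ vanishes on the hyperplane $\ker\xi\oplus[\fn,\fn]$. By $(\mathrm A_j)$ we get $c_j=0$, and then all $c_i$ vanish. Thus $M/[\fn,\fn]M$ is supported at the origin and is finite dimensional.

We now show, by induction on the step, that any finitely generated graded $U$-module $M$ with this last property is finite dimensional. Step one is trivial. Otherwise let $\mathfrak z\subset[\fn,\fn]$ be the last layer. By induction $M/\mathfrak zM$ is finite dimensional. By the graded Nakayama lemma, $M$ is then finitely generated over the polynomial ring on $\mathfrak z$. If $M$ were infinite dimensional, its fibre at some $\lambda\in\mathfrak z^*\setminus\{0\}$ would be non-zero. This fibre is a finite dimensional $\fn$-module on which $Z\in\mathfrak z$ acts as the scalar $\lambda(Z)$. Commutators have trace zero, so $\lambda=0$, a contradiction.
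\end{proof}

The next lemma shows how this linear system arises from maps. The linear maps $T_n$ in it are not assumed to extend to homomorphisms. They cancel when a map is compared with its translates.

\begin{lemma}\label{liouville}
Suppose $G$ satisfies $(\mathrm A_j)$, and let $\Lambda\colon H_\infty\to G_\infty$ be a graded isomorphism. Let $r_n\to\infty$, and let $W_j$-valued functions $\widetilde v_n$ converge locally uniformly to a continuous function $v$ on $\fh$.

Assume that for every $K$ there are smooth maps $F_n$ from the ball of radius $K$ about $0$ in $H_{r_n}$ to $G_{r_n}$, linear maps $T_n\colon V_1\to\fg$ converging to $\Lambda|_{V_1}$, and positive numbers $\varepsilon_n\to0$ such that
\begin{equation}\label{expansion}
\omega_{F_n}(X)=T_nX+\varepsilon_n\big([\widetilde v_n,\Lambda X]_\infty+o(1)\big),
\end{equation}
uniformly on the ball and for unit vectors $X\in V_1$. Then $v$ is a polynomial.
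\end{lemma}

\begin{proof}
Fix $g\in\fh$ and take $K>4d_\infty(0,g)$. On the ball of radius $K/2$ in $H_{r_n}$ define
\[
\Psi_n(y)=F_n(y)^{-1}F_n(0)F_n(g)^{-1}F_n(gy).
\]
Then $\Psi_n(0)=0$ and
\begin{equation}\label{psi}
\omega_{\Psi_n}(y)=\omega_{F_n}(gy)-\Ad_{\Psi_n(y)^{-1}}\omega_{F_n}(y).
\end{equation}
On horizontal unit vectors, $\omega_{F_n}$ is bounded and $\omega_{F_n}(gy)-\omega_{F_n}(y)=O(\varepsilon_n)$. Gronwall's inequality along geodesics from $0$ gives $\log\Psi_n=O(\varepsilon_n)$.

Put $Y^n=\varepsilon_n^{-1}\log\Psi_n$. Expanding \eqref{psi} to first order and using \eqref{expansion}, we obtain
\[
XY^n(y)=[\,Y^n(y)+\widetilde v_n(gy)-\widetilde v_n(y),\ \Lambda X\,]_\infty+o(1).
\]
So the functions $Y^n$ are uniformly Lipschitz for $d_{r_n}$ on the ball of radius $K/6$. A subsequence converges there to a continuous function $Y$ with $Y(0)=0$. In the sense of distributions on $H_\infty$,
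\[
XY=[Y+v_g,\Lambda X]_\infty,\qquad\text{where }v_g(y)=v(gy)-v(y).
\]
By induction on $i$ we have $\pi_iY=0$ for $i\leq j$. After identifying $H_\infty$ with $G_\infty$ by $\Lambda$, the functions $v_g,\pi_{j+1}Y,\ldots,\pi_sY$ solve the system of Lemma \ref{finite}.

Since $K$ is arbitrary, every product $P$ of $m$ horizontal vector fields annihilates $v_g$ on all of $H_\infty$. This holds for every $g$, so $Pv$ is invariant under left translations, hence constant. Thus all products of $m+1$ horizontal vector fields annihilate $v$.
\end{proof}

Fix $0<\sigma<1$. For a function $u$ on $B(R)$, put $D(x)=R-d(0,x)$ and
\[
M_\sigma(u,R)=\sup\Big\{\frac{b_u(x,r)}{r^\sigma+r^{3/2}D(x)^{-1/2}}\ :\ x\in B(R),\ 0<r\leq D(x)\Big\}.
\]
This is finite if $\nabla u$ is bounded. When it is large, we can extract a function which is not a polynomial.

\begin{lemma}\label{blowup}
Let $u_n$ be smooth functions on $B(R_n)$, with values in a fixed Euclidean space and $|\nabla u_n|\leq L_n$. Suppose $M_n=M_\sigma(u_n,R_n)$ satisfies $M_n/L_n\to\infty$. After passing to a subsequence, there are balls $B(x_n,r_n)$ with the following properties. Write $b_n=b_{u_n}(x_n,r_n)$ and $D_n=D(x_n)$, and let $a_n$ be a best affine approximation of $u_n$ on $B(x_n,r_n)$.
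\begin{enumerate}
\item $r_n\geq M_n/(2L_n)$, $\ M_n/2\leq b_n\leq L_nr_n$, and $D_n/r_n\to\infty$.
\item For $y\in B(x_n,D_n/2)$ and $0<r\leq D_n/2$,
\[
b_{u_n}(y,r)\leq3b_n\max\{(r/r_n)^\sigma,(r/r_n)^{3/2}\}.
\]
\item The functions $\widetilde v_n(y)=b_n^{-1}(u_n-a_n)(x_n\delta_{r_n}y)$ converge locally uniformly to a continuous function which is not a polynomial.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose the balls so that $b_n\geq\frac12M_n(r_n^\sigma+r_n^{3/2}D_n^{-1/2})$. Since $b_n\leq L_nr_n$, both $r_n^{1-\sigma}$ and $(D_n/r_n)^{1/2}$ are at least $M_n/(2L_n)$. This gives (1). Statement (2) follows from the definition of $M_n$, because $D(y)\geq D_n/2$.

For (3) we work in $H_{r_n}$. An affine function bounded by $\beta$ on a ball of radius $\rho$ has slope at most $\beta/\rho$. Compare the best approximations of $\widetilde v_n$ on the balls of radii $1,2,4,\ldots$ about $0$, using (2). This gives $|\widetilde v_n|\leq CK^{3/2}$ on the ball of radius $K\geq1$, for large $n$.

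Now make the same comparison on the balls of radii $1,\frac12,\frac14,\ldots$ about a point of that ball. The slope at radius $\rho\leq1$ is at most $C_K\rho^{\sigma-1}$, so $\widetilde v_n$ oscillates by at most $C_K\rho^\sigma$ on such a ball. Hence a subsequence converges locally uniformly to a continuous function $v$ of growth $O(K^{3/2})$.

If $v$ were a polynomial, it would be affine. This is impossible, since every $\widetilde v_n$ is at distance one from the affine functions on the unit ball.
\end{proof}

\subsection{The first layer}

We now use condition $(\mathrm R)$. It gives an approximation with error $o(r)$, which we improve to $O(r^\sigma)$ for every $\sigma>0$.

\begin{proposition}\label{first}
Suppose $G$ satisfies $(\mathrm R)$ and $(\mathrm A_1)$. Let $F\colon H\to G$ be a smooth quasi-isometry with $\omega_F$ bounded. Then there is a graded isomorphism $A\colon H_\infty\to G_\infty$ such that, for every $\sigma>0$,
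\[
|p(F(x))-Ap(x)|\leq C_\sigma(1+d(0,x))^\sigma\qquad\text{for all }x\in H .
\]
\end{proposition}

\begin{proof}
Let $u=p\circ F$. Take any points $x_n$ and any $r_n\to\infty$. A subsequence of the rescalings of $F(x_n)^{-1}F$ at $(x_n,r_n)$ converges locally uniformly to a bi-Lipschitz homeomorphism $H_\infty\to G_\infty$ fixing $0$. By Theorem \ref{pansu} the two cones are isomorphic, and by $(\mathrm R)$ the limit is a graded isomorphism $\Lambda$. Along this subsequence, the slopes of the best affine approximations of $u$ on $B(x_n,r_n)$ converge to $\Lambda|_{V_1}$. It also follows that
\begin{equation}\label{flat}
\sup_{x\in H}b_u(x,r)=o(r)\qquad\text{as }r\to\infty .
\end{equation}

Fix $0<\sigma<1$. We claim that $M_\sigma(u,R)$ is bounded independently of $R$. If not, apply Lemma \ref{blowup} with $u_n=u$. Put $v=u-a_n$, and let $\Lambda_n$ be the slope of $a_n$. We may assume $\Lambda_n\to\Lambda|_{V_1}$ as above. We have $b_n\to\infty$, and $\varepsilon_n=b_n/r_n\to0$ by \eqref{flat}.

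Fix $K$. The following estimates hold on $B(x_n,Kr_n)$, for horizontal unit vectors $X$, with constants independent of $n$. There $|v|\leq Cb_n$ and $|Xv|\leq C$. The quadratic term $[v,Xv]_\infty$ is thus as large as the linear one, but it is almost a derivative.

\begin{claim}
There is a smooth $W_2$-valued function $q$ with $|q|\leq Cb_n^2$ and $Xq=\frac12[v,Xv]_\infty+o(b_n)$.
\end{claim}

\begin{proof}
Let $\rho_i=2^{-i}r_n$, and choose $I$ with $1\leq\rho_I<2$. Write $v=\sum_{i=0}^{I+1}v_i$, where
\[
v_0=S_{\rho_0}v,\qquad v_i=S_{\rho_i}v-S_{\rho_{i-1}}v\quad(1\leq i\leq I),\qquad v_{I+1}=v-S_{\rho_I}v .
\]
By \eqref{smooth} and Lemma \ref{blowup}(2), we have $|v_i|\leq Cb_n2^{-i\sigma}$ for all $i$. By \eqref{smooth} and the Lipschitz bound, the numbers $\tau_{n,i}=\sup|\nabla v_i|$ are uniformly bounded. For each fixed $i$ they tend to zero as $n\to\infty$, by \eqref{smooth} and \eqref{flat}.

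Let $q=\frac12\sum_{i<m}[v_i,v_m]_\infty$. Then $|q|\leq Cb_n^2$, and
\[
\tfrac12[v,Xv]_\infty-Xq=\tfrac12\sum_i[v_i,Xv_i]_\infty+\sum_{i<m}[v_m,Xv_i]_\infty .
\]
The right side is at most $Cb_n\sum_i2^{-i\sigma}\tau_{n,i}$, which is $o(b_n)$ by dominated convergence.
\end{proof}

Since $\pi_1\omega_F(X)=\Lambda_nX+Xv$, formula \eqref{gauge} shows that the logarithmic derivative of $F\exp(-v)$, evaluated on $X$, has components
\[
\Lambda_nX\ \text{ in }W_1,\qquad [v,\Lambda_nX]_\infty+\tfrac12[v,Xv]_\infty+O(1)\ \text{ in }W_2,
\]
and $O(b_n^{i-1})$ in $W_i$ for $i\geq3$. Now let $F'=F\exp(-v)\exp(-q)$. Using \eqref{gauge} again, with $|q|\leq Cb_n^2$ and $|Xq|\leq Cb_n$, we get
\[
\pi_1\omega_{F'}(X)=\Lambda_nX,\qquad\pi_2\omega_{F'}(X)=[v,\Lambda_nX]_\infty+o(b_n),
\]
and $\pi_i\omega_{F'}(X)=O(b_n^{i-1})$ for $i\geq3$.

By \eqref{scale}, the rescalings of $F'$ at $(x_n,r_n)$ satisfy \eqref{expansion} with $j=1$ and $T_n=\Lambda_n$. Indeed, the layers $i\geq3$ contribute only $O(\varepsilon_n^2)$. Lemma \ref{liouville} shows that the limit of $\widetilde v_n$ is a polynomial, contradicting Lemma \ref{blowup}(3).

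Thus $M_\sigma(u,R)\leq C_\sigma$. Letting $R\to\infty$ gives $b_u(0,r)\leq C_\sigma r^\sigma$ for all $r$. The slopes of the best approximations on $B(2^i)$ and $B(2^{i+1})$ therefore differ by $O(2^{i(\sigma-1)})$. They converge at this rate to a linear map, which extends to a graded isomorphism $A$ by the first paragraph. The stated estimate follows.
\end{proof}

\section{Straightening and quasi-isometries}

Proposition \ref{first} identifies the cones. The next example shows how much information is still missing.

\begin{example}\label{moduli}
Let $L_1\oplus L_2\oplus L_3$ be the free nilpotent Lie algebra of step three on five generators. Let $E\subset L_2$ be a six-dimensional subspace whose infinitesimal stabilizer in $\mathfrak{gl}(L_1)$ consists of scalars. One is constructed in the proof of Corollary \ref{generic}. Put $W_2=L_2/E$ and $W_3=L_3/[L_1,E]$. Then $\dim W_2=4$ and $\dim W_3\geq40-30=10$.

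For $c\in\Hom(E,W_3)$, impose the relations $e+c(e)=0$ for $e\in E$. The resulting groups all have the same cone, and they depend on at least $60$ parameters. An isomorphism changes $c$ only through a graded automorphism of the cone and an element of $\Hom(L_1,W_2)$. These give at most $21$ parameters, so there are continuum many isomorphism classes. By Corollary \ref{scalar} below, no two classes are quasi-isometric.
\end{example}

In this section we treat the higher layers, prove the main theorem, and verify its hypotheses in examples.

\subsection{The higher layers}

Fix a graded isomorphism $A\colon H_\infty\to G_\infty$.

\begin{definition}
Let $j\geq2$. An \emph{approximation of order $j$} is a sequence of smooth maps $F_n\colon B(R_n)\to G$, with $R_n\to\infty$, whose logarithmic derivatives $\omega_n$ have the following properties.
\begin{enumerate}
\item $\pi_1\omega_n=A\circ p$, and $\sup|\omega_n|\leq R_n^{o(1)}$.
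\item For some $\theta>0$ independent of $n$, and all $i<j$, the function $\pi_i\omega_n$ is within $R_n^{-\theta}$ of a constant.
\end{enumerate}
\end{definition}

\begin{proposition}\label{next}
Let $j\geq2$, and suppose $G$ satisfies $(\mathrm A_j)$. If there is an approximation of order $j$, then there is one of order $j+1$.
\end{proposition}

\begin{proof}
We mostly omit the index $n$. Let $\overline\omega=\int\chi_R\,\omega$ and $\eta=\omega-\overline\omega$. The component $\pi_j[\omega(X),\omega(Y)]$ depends only on the $\pi_i\omega$ with $i<j$. So it is within $R^{-\theta+o(1)}$ of a constant. By \eqref{MC} and \eqref{average}, the $2$-form
\[
d(\pi_j\eta)(X,Y)=\pi_j\overline\omega([X,Y])-\pi_j[\omega(X),\omega(Y)]
\]
is $O(R^{-\theta'})$ for some fixed $\theta'>0$.

Let $\rho=R^\kappa$, where $\kappa>0$ is small and fixed. The Euclidean segments from $0$ to points of $B(\rho)$ lie in $B(R)$. Integrate $\pi_j\eta$ along them to define a smooth function $u\colon B(\rho)\to W_j$. The coordinate frame and the left invariant frame are related by polynomial matrices. Hence the homotopy formula gives $\pi_j\eta-du=O(\rho^CR^{-\theta'})$, with $C$ depending only on $H$. For $\kappa$ small enough and $n$ large, we therefore have on $B(\rho)$
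\begin{equation}\label{split}
\omega=\overline\omega+du+\zeta,\qquad|\pi_i\zeta|\leq\rho^{-s}\quad\text{for }i\leq j .
\end{equation}
Choose $L=L_n\to\infty$ with $L=R^{o(1)}$ which bounds $|\omega|$, $|du|$ and $|\zeta|$.

Fix $0<\sigma<1$. We claim that
\begin{equation}\label{Mbound}
M_\sigma(u_n,\rho_n)\leq L_n^4\qquad\text{for all large }n .
\end{equation}
If not, apply Lemma \ref{blowup} along a subsequence. Writing $r=r_n$ and $b=b_n$, we have
\[
L^3/2\leq r\leq\rho,\qquad L^4/2\leq b\leq Lr .
\]
Put $v=u-a_n$ and $T=\overline\omega+da_n$. Then $T$ is constant, $|T|\leq CL$, and $\pi_1T=A\circ p$. Put also $\varepsilon=br^{-j}$, so that $\varepsilon\leq L/r\to0$.

Fix $K$. On $B(x_n,Kr)$ we have $|v|\leq Cb$. Let $F'=F\exp(-v)$. By \eqref{gauge} and \eqref{split}, for horizontal unit vectors $X$,
\[
\omega_{F'}(X)=TX+[v,AX]_\infty+\zeta(X)+\sum_{m\geq1}E_m .
\]
Here $E_m$ collects the remaining terms with $m$ factors $\ad_v$, so $|E_m|\leq CLb^m$. We have $E_m\in\fg^{mj+1}$. Since $\pi_1\omega=A\circ p$ and $2j\geq j+2$, we also have $E_1\in\fg^{j+2}$.

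Rescale $F'$ at $(x_n,r)$ and use \eqref{scale}. The term $TX$ becomes $T_nX$, with $T_n$ constant and $T_n=A|_{V_1}+O(L/r)$. The term $[v,AX]_\infty$ becomes $\varepsilon[\widetilde v_n,AX]_\infty$. Up to constant factors, the other terms are bounded as follows:
\[
\begin{array}{ll}
\pi_i\zeta,\ i\leq j: & \rho^{-s}\leq r^{-j}=\varepsilon/b,\\[2pt]
\pi_i\zeta,\ i>j: & Lr^{-j}=\varepsilon L/b,\\[2pt]
E_1: & Lbr^{-j-1}=\varepsilon L/r,\\[2pt]
E_m,\ m\geq2: & L\varepsilon^m\leq\varepsilon L^2/r .
\end{array}
\]
All of these are $o(\varepsilon)$, so \eqref{expansion} holds with $\Lambda=A$. Lemma \ref{liouville} now contradicts Lemma \ref{blowup}(3). This proves \eqref{Mbound}.

Let $R'=\rho^{1/3}$. By \eqref{Mbound}, $b_u(0,R')\leq L^4(R'^\sigma+1)$ for large $n$. Since $\sigma$ is arbitrary, $b_u(0,R')\leq R'^{\,o(1)}$.

Let $a$ be a best affine approximation of $u$ on $B(R')$, and replace $F$ by $F\exp(a-u)$ on that ball. Both $u-a$ and its differential are bounded by $R'^{\,o(1)}$. By \eqref{gauge}, so is the new logarithmic derivative. Modulo $\fg^{j+1}$ this derivative equals
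\[
\omega-du+da=\overline\omega+da+\zeta ,
\]
and its $W_1$-component is unchanged. By \eqref{split}, the new maps form an approximation of order $j+1$.
\end{proof}

\subsection{The classification theorem}

The last ingredient is a standard fact from real algebraic geometry \cite[Proposition 2.6.2]{BCR}, applied to the function $1/P$. If a polynomial $P$ is positive at every point of a finite dimensional real affine space, then there are $c,N>0$ with
\begin{equation}\label{power}
P(T)\geq c(1+|T|)^{-N}\qquad\text{for all }T .
\end{equation}

\begin{theorem}\label{main}
Let $G$ be a simply connected nilpotent Lie group, and let $k\geq1$ be such that $\fg^{k+1}$ is abelian. Suppose $G$ satisfies $(\mathrm R)$ and $(\mathrm A_1),\ldots,(\mathrm A_k)$. Let $H$ be any simply connected nilpotent Lie group and $F\colon H\to G$ a quasi-isometry.

Then there is an isomorphism of Lie groups $\Phi\colon H\to G$. It can be chosen so that, for every $\sigma>0$,
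\[
|p(F(x))-p(\Phi(x))|\leq C_\sigma(1+d(0,x))^\sigma\qquad\text{for all }x\in H .
\]
\end{theorem}

\begin{proof}
We may assume that $F$ is smooth and $\omega_F$ is bounded. Let $A$ be given by Proposition \ref{first}. In particular $\dim H=\dim G$.

The function $v=p\circ F-A\circ p$ has bounded differential, and $|v|\leq n^{o(1)}$ on $B(n)$. By \eqref{gauge}, the restrictions of $F\exp(-v)$ to the balls $B(n)$ form an approximation of order $2$. Applying Proposition \ref{next} for $j=2,\ldots,k$, we obtain an approximation of order $k+1$.

Let $\omega_n$ be its logarithmic derivatives, and put $T_n=\int\chi_{R_n}\omega_n$ and $\eta_n=\omega_n-T_n$. Up to an error $O(R_n^{-\theta})$, the form $\eta_n$ takes values in the abelian algebra $\fg^{k+1}$. So for unit vectors $X,Y\in\fh$,
\begin{align*}
[\omega_n(X),\omega_n(Y)]&=[T_nX,T_nY]+[T_nX,\eta_n(Y)]+[\eta_n(X),T_nY]\\
&\qquad+O(R_n^{-\theta+o(1)}).
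\end{align*}
The two middle terms have mean zero against $\chi_{R_n}$. By \eqref{average}, there is a fixed $\theta'>0$ with
\[
T_n[X,Y]-[T_nX,T_nY]=O(R_n^{-\theta'}).
\]

On the affine space of linear maps $T\colon\fh\to\fg$ with $\pi_1T=A\circ p$, consider the polynomial
\[
P(T)=\sum_{\alpha,\beta}\big|T[X_\alpha,X_\beta]-[TX_\alpha,TX_\beta]\big|^2,
\]
where $(X_\alpha)$ is a basis of $\fh$. Each $T_n$ belongs to this space, and
\[
|T_n|\leq R_n^{o(1)},\qquad P(T_n)=O(R_n^{-2\theta'}).
\]
This is incompatible with \eqref{power}. Hence $P$ has a zero $T$, which is a Lie algebra homomorphism.

Since $\pi_1T=A\circ p$ is onto $W_1$, the image of $T$ generates $\fg$. So $T$ is surjective, and by equality of dimensions it is an isomorphism. The corresponding group isomorphism $\Phi$ satisfies $p\circ\Phi=A\circ p$, and the estimate is that of Proposition \ref{first}.
\end{proof}

\begin{corollary}\label{discrete}
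Let $G$ be as in Theorem \ref{main}. Every finitely generated group quasi-isometric to $G$ has a subgroup of finite index isomorphic to a lattice in $G$.
\end{corollary}

\begin{proof}
Such a group has polynomial growth. By Gromov's theorem \cite{Gro}, it has a torsion-free nilpotent subgroup of finite index. This subgroup is a lattice in its Malcev completion $H$. Then $H$ is quasi-isometric to $G$, and Theorem \ref{main} applies.
\end{proof}

\subsection{Groups satisfying the hypotheses}

We call $G$ \emph{quasi-isometrically rigid} if every simply connected nilpotent Lie group quasi-isometric to $G$ is isomorphic to $G$.

\begin{corollary}\label{unitri}
Let $n\geq4$. Every simply connected nilpotent Lie group whose cone is the group $\mathrm{UT}_n(\R)$ of upper unitriangular matrices is quasi-isometrically rigid. In particular, a finitely generated group quasi-isometric to $\mathrm{UT}_n(\mathbb Z)$ is virtually a lattice in $\mathrm{UT}_n(\R)$.
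\end{corollary}

\begin{proof}
Identify $\mathrm{UT}_n(\R)$ with the open Bruhat cell of the flag manifold of $\R^n$. By \cite{KMX}, a quasiconformal map between domains of this group is the restriction of a projective transformation, possibly composed with duality. If it maps the whole cell onto itself, then it is affine. So $(\mathrm R)$ holds.

The set of $a\in W_j\otimes\C$ for which $\ad_a$ has rank at most one is a closed cone, invariant under the diagonal torus. If it is not $\{0\}$, it therefore contains a matrix unit $e_{i,i+j}$. But $\ad_{e_{i,i+j}}$ has rank $n-1-j$. So $(\mathrm A_j)$ holds for $j\leq n-3$.

The step is $n-1$, and $k=\lfloor(n-1)/2\rfloor\leq n-3$. Apply Theorem \ref{main} and Corollary \ref{discrete}.
\end{proof}

Next we consider cones with as few symmetries as possible. We say that $G_\infty$ has \emph{only scalar derivations} if every graded derivation acts on $W_1$ as a scalar.

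\begin{corollary}\label{scalar}
Let $G$ be non-abelian of step $s$, and suppose $G_\infty$ has only scalar derivations. Then $(\mathrm R)$ and $(\mathrm A_1)$ hold. Consequently $G$ is quasi-isometrically rigid if it is metabelian, in particular if $s\leq3$. It is also quasi-isometrically rigid if $(\mathrm A_j)$ holds for $2\leq j\leq s/2$.
\end{corollary}

\begin{proof}
The graded automorphisms of $G_\infty$ form a real algebraic group, which by hypothesis is finite modulo dilations. So they act on $W_1$ by similarities of some inner product. By Theorem \ref{pansu}, every bi-Lipschitz homeomorphism of $G_\infty$ is $1$-quasiconformal for this inner product. It is therefore smooth and conformal \cite{CC}.

By \cite{CO}, conformal maps are affine unless the group is the nilpotent Iwasawa factor of a simple Lie group of real rank one. The non-abelian groups of that kind have non-scalar graded derivations. This proves $(\mathrm R)$.

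Suppose $(\mathrm A_1)$ fails for $a\in W_1\otimes\C$. Since $W_1$ generates, we can write $[a,\cdot\,]_\infty=\nu(\cdot)b$, where $\nu$ is a non-zero functional vanishing on the derived algebra. Then $X\mapsto\nu(X)a$ is a complex graded derivation of rank one. Its real or imaginary part is not scalar on $W_1$, a contradiction.

The remaining statements are Theorem \ref{main} with $k=1$ and with $k=\lfloor s/2\rfloor$.
\end{proof}

\begin{corollary}\label{generic}
In each of the following families, the group is quasi-isometrically rigid for a non-empty Zariski open set of relators.
\begin{enumerate}
\item Quotients of the free metabelian nilpotent Lie algebra of step $s\geq3$ on $r\geq5$ generators by $r+1$ relators in the derived algebra.
\item Quotients of the free nilpotent Lie algebra of step $s$ on $r\geq2$ generators by one relator in the $\ell$th term of the lower central series, where $5\leq\ell\leq s\leq2\ell-3$.
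\end{enumerate}
\end{corollary}

\begin{proof}
Let $E$ be the span of the lowest degree parts of the relators, which have degree $2$ in (1) and degree $\ell$ in (2). Every graded derivation of the cone comes from some $D\in\mathfrak{gl}_r$ preserving $E$. The condition that only scalars preserve $E$ is Zariski open. In each case we show that some $E$ satisfies it. Indices of the generators $e_i$ are taken modulo $r$.

(1) Let $E\subset\Lambda^2\R^r$ be spanned by the $e_i\wedge e_{i+1}$ and by $w=\sum e_i\wedge e_j$. The sum runs over the pairs $1\leq i<j\leq r$ which are not cyclically adjacent. Suppose $D$ preserves $E$.

The term $e_{i+2}\wedge e_{i+4}$ occurs in $w$ but not in $D(e_i\wedge e_{i+1})$. So $D(e_i\wedge e_{i+1})$ involves only adjacent pairs, which forces $De_i\in\operatorname{span}(e_i,e_{i+1},e_{i+2})$. In the same way $De_i\in\operatorname{span}(e_i,e_{i-1},e_{i-2})$. As $r\geq5$, we get $De_i=\lambda_ie_i$.

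Now $Dw\in E$ gives $\lambda_i+\lambda_{i+2}=\lambda_i+\lambda_{i+3}$ for all $i$, so $D$ is scalar. The groups are metabelian, and Corollary \ref{scalar} applies.

(2) Let $E$ be spanned by $w=\sum_i\ad_{e_i}^{\ell-1}e_{i+1}$, expanded in the tensor algebra, and suppose $Dw\in E$. For $j\neq i$, the word $e_i^{\ell-2}e_je_{i+1}$ does not occur in $w$. Since $\ell\geq5$, only the $i$th summand contributes to its coefficient in $Dw$. This coefficient is the $e_j$-component of $De_i$, multiplied by $1$ if $j\neq i+1$ and by $2-\ell$ if $j=i+1$. Hence $De_i=\lambda_ie_i$.

It follows that $(\ell-1)\lambda_i+\lambda_{i+1}$ is independent of $i$. The deviations $\mu_i$ of the $\lambda_i$ from their mean then satisfy $\mu_{i+1}=-(\ell-1)\mu_i$ cyclically, so they vanish. Thus $D$ is scalar.

Finally, let $2\leq j\leq s/2$, so that $j+1<\ell$. The cone agrees with the free Lie algebra in degrees below $\ell$. In a free Lie algebra, the centralizer of a non-zero element of degree one is its span. So for non-zero $a\in W_j\otimes\C$, the map $[a,\cdot\,]_\infty$ is injective on $W_1\otimes\C$. This gives $(\mathrm A_j)$, and Corollary \ref{scalar} applies.
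\end{proof}

\end{document}
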